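# Reduction to depth zero for $p$-adic classical groups in every odd residual characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a classical group, or an inner form of one, over a non-archimedean local field of odd residual characteristic $p$. We prove that every block of smooth representations of $G$ over $\mathbb Z[1/p,\mu_{p^\infty}]$ is equivalent to the depth-zero category of an explicit centralizer in $G$. There is no tameness assumption. This is the reduction to depth zero conjectured by Helm, Kurinczuk, Skodlerack and Stevens. We deduce it from a general theorem: the intertwining formula for Heisenberg representations already forces such an equivalence. The sign obstruction is removed by determinants of Steinberg representations. We also obtain an Euler–Poincaré formula for the projector onto each block, and the exactness of the Broussous–Schneider complex for all smooth representations with integral coefficients.

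## 1. Introduction

Let $F$ be a non-archimedean local field of residual characteristic $p$. Put $R_0=\mathbb Z[1/p,\mu_{p^\infty}]\subset\mathbb C$, and let $R$ be any commutative $R_0$-algebra. In this introduction $G$ is either

* a symplectic, special orthogonal or unitary group, or an inner form of one, with $p$ odd; or
* an inner form of $\mathrm{GL}_n(F)$, with $p$ arbitrary.

An *endo-parameter* $\mathfrak t$ is an intertwining class of semisimple characters for $G$. The category of smooth $R$-representations decomposes as
$$\mathrm{Rep}_R(G)=\prod_{\mathfrak t}\mathrm{Rep}_R(\mathfrak t),$$
and for $R=R_0$ this is the block decomposition [HKSS1].

A semisimple character is attached to an element $\beta$ of the Lie algebra of $G$. The centralizer $H=G_\beta$ is a product of general linear and classical groups over extensions of $F$, which may be wildly ramified or inseparable. For a point $x$ of the extended building of $H$, let $H_x$ be its stabilizer and $H_x^+$ the pro-$p$ radical of its parahoric subgroup. The depth-zero category $\mathrm{Rep}_R(H)_0$ consists of the representations generated by their $H_x^+$-fixed vectors, as $x$ varies. At each rational point $x$, the semisimple character determines a pro-$p$ group $J_x^1\subset G$ and a Heisenberg representation $\eta_x$ of it.

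**Theorem A.** *Let $\mathfrak t$ be the endo-parameter of a semisimple character attached to $\beta$, and let $H=G_\beta$. There is an $R$-linear equivalence*
$$\mathcal F:\mathrm{Rep}_R(H)_0\xrightarrow{\ \sim\ }\mathrm{Rep}_R(\mathfrak t),$$
*compatible with extension of scalars. Moreover, the $\eta_x$ have extensions $\kappa_x$ to $H_xJ^1_x$ such that*
$$\mathcal F(\mathrm{ind}_K^H\tau)\cong\mathrm{ind}_{KJ_x^1}^G(\kappa_x\otimes\tau)$$
*for every group $H_x^+\subset K\subset H_x$ and every $R$-representation $\tau$ of $K/H_x^+$.*

Thus the blocks, irreducible representations, Ext groups and Bernstein centre of $G$ are computed in depth zero, over $\mathbb C$, $\overline{\mathbb F}_\ell$ and $\overline{\mathbb Z}_\ell$ ($\ell\ne p$) alike. The Hecke algebra of $\kappa_x\otimes\tau$ in $G$ is isomorphic to that of $\tau$ in $H$.

### Previous results

* For inner forms of $\mathrm{GL}_n$, the reduction to depth zero is due to Chinello [Ch], who computed Hecke algebras by generators and relations. For complex representations of $\mathrm{GL}_n(F)$ it goes back to Bushnell and Kutzko [BK].
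* For tame groups with $p$ prime to the order of the Weyl group, it was proved over $\mathbb C$ by Adler, Fintzen, Mishra and Ohara [AFMO], and over $\mathbb Z[\mu_{4p^\infty},1/\sqrt p]$ by Dat and Fintzen [DF]. For smaller odd $p$, under a torsion-prime hypothesis, [DF] treats those wild inertia parameters whose centralizer is a Levi subgroup. Its introduction raises the case of classical groups with $p\neq2$ as a problem.
* Helm, Kurinczuk, Skodlerack and Stevens conjectured the reduction for classical groups; see [HKSS1, §1.3]. Under a hypothesis on compatible $\beta$-extensions, they reduced the *parametrization* of blocks to depth zero. Compatible $\beta$-extensions are studied further by Skodlerack and Ye [SY].
* Over $\mathbb C$, Heiermann [He] used the Arthur–Mœglin classification to obtain equivalences with unipotent categories, for quasi-split classical groups and their pure inner forms.
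* Broussous and Schneider [BS] attached a chain complex to each representation in a simple Bernstein block of $\mathrm{GL}_n(F)$. They conjectured that it is exact and proved this for the discrete series. Navarro [Na] proved it for admissible complex representations.

### What is new

The main new result is Theorem A for classical groups and their inner forms, for all blocks and all odd $p$. For example, it covers the wild blocks of $\mathrm{Sp}_{2n}(F)$ for $3\le p\le n$. Even for tame blocks, it needs neither $\sqrt{-1}$ nor $\sqrt p$ in the coefficients.

Theorem A follows from Theorem B in §2, which concerns arbitrary reductive groups. Its only representation-theoretic hypothesis is an intertwining formula, so the inductive construction of semisimple characters is never used. Theorem 6.1 gives the projector onto $\mathrm{Rep}_R(\mathfrak t)$. Theorem C gives resolutions for classical groups, and proves the Broussous–Schneider conjecture over any $R$ without admissibility. We do not treat classical groups with $p=2$, or compatibility with parabolic induction.

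### Method

The intertwining formula produces a coefficient system on the building of $H$, with values in representations of $G$. It is equivariant for a central extension $\widetilde H$ of $H$ (§3). The main step is to show that $\widetilde H$ splits (§4). The homology of the system is then a Morita bimodule (§§5–6).

Several ideas come from earlier work. The representations $\rho_c$ below generalize the $\eta(\mathfrak A)$ of [BK] and [BS]. Building equivalences from coefficient systems is the strategy of [D2] and [DF]. Determinant normalizations and signs of permutations occur in the study of $\beta$-extensions in [BK], [Bl] and [BHS]. Our Steinberg sign plays the role that the quadratic twist of [FKS] plays in the tame case.

## 2. The general theorem

### Buildings

A *$p$-adic group* $L$ means a finite product of groups of rational points of connected reductive groups over local fields of residual characteristic $p$. Its extended building is $\mathcal B(L)=\mathcal B'(L)\times\mathfrak a_L$, where $\mathcal B'(L)$ is the reduced building. Facets of $\mathcal B(L)$ are preimages of facets of $\mathcal B'(L)$.

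Let $L^1$ be the kernel of the translation action on $\mathfrak a_L$. Let $L_x\supset L_{x,0}\supset L_x^+$ be the stabilizer of $x\in\mathcal B(L)$, its parahoric subgroup, and the pro-$p$ radical of the latter. We use these standard facts (see [KP] and [SS, Ch. I]).

* **(B1)** $L_y^+\subset L_x^+$ if and only if $y$ lies in the closure of the facet of $x$. This holds for all $x$ near $y$. In that case $L_x^+$ fixes $y$ and normalizes $L_y^+$.
* **(B2)** If $z\in[x,y]$, then $L_x^+\cap L_y^+\subset L_z^+\subset L_y^+L_x^+$.
* **(B3)** For a facet $\sigma$ and a point $x$, let $\sigma_x$ be the facet containing $(1-t)y+tx$ for $y\in\sigma$ and small $t>0$. The stabilizer $K$ of $\sigma$ in $L_x^+$ fixes $\sigma$ pointwise, and $KL_\sigma^+=L_{\sigma_x}^+$.
* **(B4)** The subgroup $L^\flat\subset L^1$ generated by the parahorics acts on $\mathcal B'(L)$ with a closed chamber $\overline C$ as strict fundamental domain. The stabilizers are the parahorics. Hence $L^\flat$ is the direct limit of the parahorics of the faces of $C$ [BH, II.12.21].

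The depth-zero category is a direct factor of $\mathrm{Rep}_R(L)$ [D1, Appendix].

### Heisenberg systems

Let $G$ be any connected reductive group over $F$. Let $H\subset G$ be a closed subgroup which is a $p$-adic group, and write $\mathcal B=\mathcal B(H)$. We assume:

* **(H1)** There is an $H$-equivariant injection $\mathcal B\subset\mathcal B(G)$ mapping each apartment affinely into an apartment, and $H\cap G_x^+=H_x^+$ for $x\in\mathcal B$.
* **(H2)** The indices $[H_x:H_{x,0}]$ are prime to $p$.
* **(H3)** There is a Levi subgroup $M=M_0\times\dots\times M_r$ of $G$ with $\mathcal B\subset\mathcal B(M)$ and $H=H_0\times\dots\times H_r$, where $H_i\subset M_i$. The group $H_0$ has compact centre. For $i\geq1$, we have $H_i/H_i^1\cong\mathbb Z$, and $H_i$ contains a one-dimensional split torus $A_i$ central in $M_i$. Finally, $M$ is the centralizer of $A=A_1\cdots A_r$.

Condition (H3) is automatic if $H$ has compact centre: take $r=0$ and $M=G$.

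**Definition.** Let $\mathcal X\subset\mathcal B$ meet every facet of $\mathcal B(G)$ that meets $\mathcal B$. A *Heisenberg system* consists of open subgroups $H_x^+\subset J_x\subset G_x^+$ of $G$ and irreducible smooth complex representations $\eta_x$ of $J_x$, for $x\in\mathcal X$, such that for all $x,y\in\mathcal X$ and $g\in G$,
$$\dim\mathrm{Hom}_{J_y\cap gJ_xg^{-1}}({}^g\eta_x,\eta_y)=\begin{cases}1&\text{if }g\in J_yHJ_x,\\0&\text{otherwise.}\end{cases}\tag{$*$}$$

Let $\mathcal H_R(G)$ be the algebra of locally constant, compactly supported $R$-valued distributions. An irreducible representation $\rho$ of an open pro-$p$ subgroup defines an idempotent $e_\rho\in\mathcal H_{R_0}(G)$. Let $\mathrm{Rep}_R(G)_\eta$ be the category of representations $V$ generated by the $e_{\eta_x}V$.

**Theorem B.** *Assume (H1)–(H3), and let $\eta$ be a Heisenberg system. Then $\mathrm{Rep}_R(G)_\eta$ is a direct factor of $\mathrm{Rep}_R(G)$. There is a smooth $R_0[G\times H]$-module $\mathcal W$ such that, for every $R$, the coinvariants functor*
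$$\mathcal F(\pi)=(\mathcal W\otimes_{R_0}\pi)_H$$
*is an equivalence $\mathrm{Rep}_R(H)_0\to\mathrm{Rep}_R(G)_\eta$.*

## 3. A central extension of $H$

### 3.1. Cells

A *cell* is a nonempty intersection of $\mathcal B$ with a facet of $\mathcal B(G)$. For $x$ in a cell $c$, put $U_c=G_x^+$ and $H_c^+=H\cap U_c$. By (H1) and (B1), each cell is a convex polyhedron inside one facet of $\mathcal B$. Write $d\le c$ if $U_d\subset U_c$.

A segment passes through finitely many cells $c_0,\dots,c_n$, and consecutive ones are comparable. By (B2) and induction,
$$U_{c_n}\cdots U_{c_0}=U_{c_n}U_{c_0},\qquad H^+_{c_n}\cdots H^+_{c_0}=H^+_{c_n}H^+_{c_0}.\tag{1}$$

**Lemma 3.1.** *If $Y\subset\mathcal B$ is a nonempty convex union of cells, the poset of cells in $Y$ has contractible nerve.*

*Proof.* Give the poset the topology whose open sets are the upward closed sets. The natural map from $Y$ is continuous by (B1). The basic open set $\{c\ge d\}$ is contractible. Its preimage $\{x\in Y:U_d\subset G_x^+\}$ is convex by (B2), hence also contractible. By [Mc, Theorems 2 and 6], the nerve is weakly equivalent to $Y$. ∎

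### 3.2. The representations $\rho_c$

We realize $\mathrm{ind}_U^G\rho$ on compactly supported functions satisfying $f(ug)=\rho(u)f(g)$. A $G$-map $T:\mathrm{ind}_U^G\rho\to\mathrm{ind}_{U'}^G\rho'$ is given by a compactly supported kernel:
$$(Tf)(g)=\sum_{k\in U\backslash G}T(gk^{-1})f(k),\qquad T(u'gu)=\rho'(u')T(g)\rho(u).$$
The *support* of $T$ is the support of its kernel. It satisfies $\operatorname{supp}(T'T)\subset\operatorname{supp}(T')\operatorname{supp}(T)$.

For $x\in\mathcal X\cap c$, put $\rho_x=\mathrm{Ind}_{J_x}^{U_c}\eta_x$. Let $y\in\mathcal X\cap d$. By $(*)$, the dimension of the space of maps $\mathrm{ind}\,\rho_x\to\mathrm{ind}\,\rho_y$ supported on $U_dgU_c$ is the number of $(J_y,J_x)$-double cosets in $U_dgU_c$ that meet $H$. It is therefore nonzero exactly when $U_dgU_c$ meets $H$, and
$$\text{this dimension}\ \le\ \#\bigl(H_d^+\backslash(H\cap U_dgU_c)/H_c^+\bigr).\tag{2}$$

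Taking $d=c$ and $g=1$ shows that $\rho_x$ is irreducible and depends only on $c$. Call it $\rho_c$. Taking $d=hc$ and $g=h$ shows that ${}^h\rho_c\cong\rho_{hc}$ for $h\in H$.

Irreducible representations of finite $p$-groups are monomial. So we can fix a model of $\rho_c$ over $R_0$ induced from a character of an open subgroup. Its rank is a power of $p$. From now on $\rho_c$ denotes this model, and
$$P_c=\mathrm{ind}_{U_c}^G\rho_c.$$

By Mackey's formula, Hom modules between direct sums of monomial representations are free over $R_0$. They commute with base change, because $p$ is invertible. Hence the maps $P_c\to P_d$ supported on $U_dgU_c$ form a free module whose rank is the dimension in (2).

**Lemma 3.2.** *Let $B$ be a monomial representation of $U_c$ such that $\mathrm{Hom}_{U_c}(\rho_c,B)$ has rank one. An element of this module is a generator if and only if it is a split injection.*

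*Proof.* Modulo any maximal ideal, $\rho_c$ is semisimple with scalar endomorphisms, hence simple. A generator is therefore injective modulo every maximal ideal. It is thus split injective over $R_0$, and over $U_c$ by averaging. Conversely, a non-unit multiple of a generator vanishes modulo some maximal ideal. ∎

In particular, any two monomial models of $\rho_c$ are isomorphic.

### 3.3. The extension

Let $d\le c$. The maps $P_c\to P_d$ supported on $U_c$ are those induced from $U_c$-maps
$$\rho_c\to B_{d,c}:=\mathrm{Ind}_{U_d}^{U_c}\rho_d.$$
By (2) they form a free module of rank one. Choose a generator $T_{d,c}$, with $T_{c,c}=1$.

For $d'\le d\le c$, the composite $T_{d',d}T_{d,c}$ is a split injection supported on $U_c$. So it is a unit multiple of $T_{d',c}$. These units form a 2-cocycle on the nerve of the poset of cells. By Lemma 3.1 we may rescale so that
$$T_{d',d}T_{d,c}=T_{d',c}.$$

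Let $\widetilde H$ be the group of pairs $\tilde h=(h,(\phi_c)_c)$, where $h\in H$ and the $\phi_c:P_c\to P_{hc}$ are isomorphisms supported on $hU_c$ satisfying
$$\phi_dT_{d,c}=T_{hd,hc}\phi_c\qquad(d\le c).$$
For a given $h$, isomorphisms $\phi_c$ with this support exist and are unique up to units. Any choice satisfies the displayed relation up to a 1-cocycle, which is a coboundary by Lemma 3.1. We obtain a central extension
$$1\to R_0^\times\to\widetilde H\to H\to1.$$
We write $\widetilde K$ for the preimage of a subgroup $K\subset H$.

If $hc=c$, put $\hat\rho_c(\tilde h)=\phi_c(h)$. Then $(\phi_cf)(g)=\hat\rho_c(\tilde h)f(h^{-1}g)$. This defines a representation $\hat\rho_c$, on the module underlying $\rho_c$, of the stabilizer of $c$ in $\widetilde H$.

For $u\in H_c^+$, let $s(u)$ be the unique lift of $u$ acting as the identity on $P_c$. Then $s$ is a homomorphism on $H_c^+$, and $\hat\rho_c(s(u))=\rho_c(u)$.

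**Lemma 3.3.**

1. *The lift $s(u)$ is independent of the cell $c$ with $u\in H_c^+$. It satisfies $\tilde h\,s(u)\tilde h^{-1}=s(huh^{-1})$.*
2. *For $d\le c$, the map $T_{d,c}$ identifies $\rho_c$ with the $s(H_c^+)$-invariants in $B_{d,c}$, and $P_c$ with those in $P_d$.*

*Proof.* (1) Suppose $d\le c$ and $u\in H_d^+$. A lift acting trivially on $P_d$ acts trivially on $P_c$, since $T_{d,c}$ is injective. In general, if $u\in H_x^+\cap H_y^+$, then $u\in H_z^+$ for all $z\in[x,y]$, and we pass along this segment. The conjugation formula follows from the definition.

(2) The algebra $\mathrm{End}_{U_c}(B_{d,c})$ consists of the endomorphisms of $P_d$ supported on $U_c$. By (2), the operators $s(u)$ for $u\in H_c^+/H_d^+$ form a basis of it. So it is the group algebra $R_0[H_c^+/H_d^+]$. If $e$ is its averaging idempotent, then $\mathrm{End}_{U_c}(eB_{d,c})=R_0$, and $eB_{d,c}$ is indecomposable. But $T_{d,c}$ embeds $\rho_c$ in it as a direct summand. ∎

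**Lemma 3.4.** *There is an $\widetilde H$-equivariant coefficient system $\sigma\mapsto P_\sigma$ on the facets of $\mathcal B$, with compatible identifications $P_\sigma=P_c$ for $c\subset\sigma$. For a face $\sigma'$ of $\sigma$, the transition map identifies $P_\sigma$ with the $s(H_\sigma^+)$-invariants of $P_{\sigma'}$. For cells $c,c'\subset\sigma$, the identification $P_c\to P_{c'}$ is supported on $U_{c'}U_c$.*

*Proof.* If $d\le c$ lie in the same facet $\sigma$, then $T_{d,c}$ is invertible by Lemma 3.3, and its inverse is also supported on $U_c$. By Lemma 3.1 for $Y=\sigma$, these maps identify all the $P_c$, $c\subset\sigma$, with one module $P_\sigma$. Computing the identification along a segment and using (1) gives its support.

For a face $\sigma'$ of $\sigma$, choose cells $d\subset\sigma'$ and $c\subset\sigma$ with $d\le c$, and take $T_{d,c}$ as transition map. For fixed $d$, the possible $c$ fill a nonempty convex set by (B1) and (B2). They form a connected poset, so the map is independent of $c$. It is unchanged if $d$ is replaced by $d'\le d$ in $\sigma'$, so it is independent of $d$. Transitivity and equivariance follow from those of the $T_{d,c}$. ∎

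## 4. The extension splits

**Theorem 4.1.** *There is a homomorphic section $H\to\widetilde H$ which equals $s$ on every $H_c^+$.*

### 4.1. The Steinberg sign

Suppose an operator permutes a finite set $Y$ of copies of a free module $W$ by a permutation $\varsigma$, with blocks $A_i$. Its determinant is
$$\operatorname{sgn}(\varsigma)^{\operatorname{rk}W}\prod_{i\in Y}\det A_i.\tag{3}$$
Let $\alpha$ be an automorphism of a group $N$ of odd order, preserving a subgroup $N'$. Translations of $N'$ are even permutations. So (3), applied to $\mathbb Z[N]$, gives
$$\operatorname{sgn}(\alpha\mid N)=\operatorname{sgn}(\alpha\mid N')\operatorname{sgn}(\alpha\mid N'\backslash N).\tag{4}$$

Let $L$ be a $p$-adic group and $x\in\mathcal B(L)$. The chambers whose closure contains $x$ are the chambers of the spherical building of $L_{x,0}/L_x^+$. Let $\mathrm{St}_x$ be the group of $\mathbb Z$-valued functions on them whose sum over the chambers containing any given panel of this spherical building is zero. This is the integral Steinberg module, and all of $L_x$ acts on it. Put
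$$\mathrm{st}^L_x(g)=\det(g\mid\mathrm{St}_x)\in\{\pm1\}.$$

**Lemma 4.2.** *Suppose $p$ is odd and $L_y^+\subset L_x^+$. For $g\in L_x\cap L_y$,*
$$\mathrm{st}^L_x(g)\,\mathrm{st}^L_y(g)=\operatorname{sgn}(g\mid L_x^+/L_y^+),$$
*where $g$ acts by conjugation.*

*Proof.* Both sides are smooth quadratic characters of $L_x\cap L_y$, so they are trivial on pro-$p$ subgroups. The groups $L_C^+$, for the chambers $C$ around $x$, lie in $L_x\cap L_y$ and generate a group transitive on these chambers. We may therefore assume that $gC=C$ for one such $C$.

By the Solomon–Tits theorem [AB, Theorem 4.73 and its proof], restriction identifies $\mathrm{St}_x$ with the module of all functions on the chambers opposite to $C$ at $x$. These chambers form a torsor under $L_C^+/L_x^+$, which has odd order. Hence $\mathrm{st}_x^L(g)=\operatorname{sgn}(g\mid L_C^+/L_x^+)$. The same holds at $y$, and (4) gives the result. ∎

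For $x$ in a cell $c$, define a homomorphism
$$\delta_x:\widetilde H_x\to R_0^\times/\mu_{p^\infty},\qquad\delta_x(\tilde h)=\mathrm{st}^G_x(h)\,\mathrm{st}^H_x(h)\det\hat\rho_c(\tilde h).$$
The target has no $p$-torsion.

**Lemma 4.3.** *For all $x,y\in\mathcal B$, the characters $\delta_x$ and $\delta_y$ have the same kernel on $\widetilde H_x\cap\widetilde H_y$.*

*Proof.* The group $H_x\cap H_y$ fixes $[x,y]$ pointwise. So we may assume $x\in c$ and $y\in d$ with $d\le c$.

Let $\tilde h$ lie over $h\in H_x\cap H_y$. Compose its action on $P_c$ and $P_d$ with the action of $h\in G$. The resulting operators commute with $T_{d,c}$ and preserve the functions supported on $U_c$. On $\rho_c$ the operator is $\hat\rho_c(\tilde h)$. On $B_{d,c}$ it is
$$f\longmapsto\bigl(u\mapsto\hat\rho_d(\tilde h)f(h^{-1}uh)\bigr).$$

The formula $\rho'(vu)=\hat\rho_d(s(v))\rho_d(u)$ defines a smooth representation of the pro-$p$ group $H_c^+U_d$. By Lemma 3.3, the image of $\rho_c$ in $B_{d,c}$ is $\mathrm{Ind}_{H_c^+U_d}^{U_c}\rho'$. This is a sum of copies of $\rho_d$ indexed by $Y=H_c^+U_d\backslash U_c$. Our operator permutes the copies, with blocks of the form $\hat\rho_d(\tilde h)\rho'(k)$. Since $\det\rho'$ takes values in $\mu_{p^\infty}$, formula (3) gives
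$$\det\hat\rho_c(\tilde h)\equiv\operatorname{sgn}(h\mid Y)^{\operatorname{rk}\rho_d}\,\det\hat\rho_d(\tilde h)^{|Y|}\pmod{\mu_{p^\infty}}.$$

If $p$ is odd, then (4) and Lemma 4.2, applied to both $G$ and $H$, give
$$\operatorname{sgn}(h\mid Y)=\operatorname{sgn}(h\mid U_c/U_d)\operatorname{sgn}(h\mid H_c^+/H_d^+)=(\mathrm{st}^G_x\,\mathrm{st}^G_y\,\mathrm{st}^H_x\,\mathrm{st}^H_y)(h).$$
If $p=2$, all signs lie in $\mu_{p^\infty}$. In both cases $\delta_x=\delta_y^{|Y|}$, and $|Y|$ is a power of $p$. ∎

### 4.2. Compact stabilizers

By (H2), the Sylow pro-$p$ subgroups of $H_x$ are the $H_C^+$, for the chambers $C$ around $x$. So $s(u)$ is defined for every pro-$p$ element $u$ of $H_x$.

**Lemma 4.4.** *There is a unique homomorphic section $s_x:H_x\to\widetilde H_x$ which equals $s$ on pro-$p$ elements and satisfies $\delta_x\circ s_x=1$. These sections are permuted by conjugation by $\widetilde H$, and $s_x=s_y$ on $H_x\cap H_y$.*

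*Proof.* Let $S$ be a Sylow pro-$p$ subgroup of $H_x$, of index $m$. Compose the transfer from $\widetilde H_x$ to $\widetilde S=R_0^\times\times s(S)$ with the projection to $R_0^\times$. This gives a character $\mu$ of $\widetilde H_x$ with $\mu(a)=a^m$ for $a\in R_0^\times$.

For a pro-$p$ element $u$, the transfer of $s(u)$ is a product of conjugates of powers of $s(u)$, each lying in $\widetilde S$. By Lemma 3.3(1), each lies in $s(S)$. Hence $\mu(s(u))=1$.

For large $k$, the character $\lambda=(\mathrm{st}^G_x\,\mathrm{st}^H_x\det\hat\rho_c)^{p^k}$ also kills all the $s(u)$. On $R_0^\times$ it is $a\mapsto a^q$, with $q$ a power of $p$. Choose integers $i,j$ with $im+jq=1$. Then $\mu^i\lambda^j$ is a retraction onto $R_0^\times$. Its kernel defines a section $s'$ which equals $s$ on pro-$p$ elements.

The character $\lambda\circ s'$ is trivial on pro-$p$ elements, so it has finite order prime to $p$. It therefore equals $\psi^q$ for some power $\psi$ of itself. The section $s_x=\psi^{-1}s'$ satisfies $\lambda\circ s_x=1$, and so $\delta_x\circ s_x=1$.

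By Lemma 4.3, the ratio $s_x/s_y$ is a character of $H_x\cap H_y$ with values in $\mu_{p^\infty}$. It is trivial on pro-$p$ elements, so it is trivial. The same argument proves uniqueness, and uniqueness gives the statement on conjugation. ∎

### 4.3. Gluing

Fix a chamber $C$ of $\mathcal B$ and a point $o$ above the barycentre of its image in $\mathcal B'(H)$. Let $N_C$ be the stabilizer of $C$ in $H$. Then
$$H=H^\flat N_C,\qquad N_C\cap H^1=H_o,\qquad N_C\cap H^\flat=H_{o,0}.$$

By (B4) and Lemma 4.4, the $s_x$ for $x\in\overline C$ glue to a homomorphic section $s^\flat$ over $H^\flat$. By Lemma 4.4 again, $\widetilde N_C$ normalizes both $s^\flat(H^\flat)$ and $s_o(H_o)$. So
$$D=s^\flat(H^\flat)\,s_o(H_o)$$
is a normal subgroup of $\widetilde H$ mapping isomorphically onto $H^1$. It contains every $s(H_c^+)$.

Using (H3), choose $\Pi_i\in H_i\cap N_C$ generating $H_i/H_i^1$. These elements generate a group $\Lambda\cong\mathbb Z^r$, and $H=H^1\rtimes\Lambda$. If $\widetilde\Lambda$ is commutative, then $D$ and arbitrary lifts of the $\Pi_i$ generate the image of the required section. Theorem 4.1 thus follows from the next lemma.

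**Lemma 4.5.** *The group $\widetilde\Lambda$ is commutative.*

*Proof.* Let $c$ be the cell of $o$, and write $U=U_c$ and $\rho=\rho_c$. We may extend scalars to $\mathbb C$. By Lemma 3.4, $\widetilde\Lambda$ acts on $P_C=P_c$, and a lift $\tilde a$ of $a\in\Lambda$ acts by an automorphism supported on $UaU$. Let $t_{\tilde a}\in\mathrm{End}(\rho)$ be the value of its kernel at $a$. It is nonzero.

The group $A$ is central in $H$, and its translations span $\mathfrak a_H$. By (H1) and (H3), we therefore have $ao=o+v(a)$ in $\mathcal B(M)$, where $v$ embeds $\Lambda$ as a lattice in $X_*(A)\otimes\mathbb R$.

Choose opposite parabolic subgroups $MN$ and $M\overline N$, and write $U=U_NU_MU_{\overline N}$ for the Iwahori decomposition. The group $\Lambda$ normalizes $U_M$. Let $\Lambda^+$ be the semigroup of those $a$ for which $aU_Na^{-1}$ and $a^{-1}U_{\overline N}a$ lie in $\ker\rho$. It contains every $a$ with $v(a)$ sufficiently far inside an open cone, so it generates $\Lambda$. For $a\in\Lambda^+$,
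$$UaU=UaU_{\overline N}=U_N\,aU_M\,U_{\overline N}.\tag{5}$$

Let $a,b\in\Lambda^+$. By (5) and uniqueness of factorization in $NM\overline N$, the only coset $Uk\subset UbU$ with $abk^{-1}\in UaU$ is $Ub$. Therefore
$$t_{\tilde a\tilde b}=t_{\tilde a}t_{\tilde b}.\tag{6}$$

Formula (5) also gives $H\cap UaU=H\cap aU_M=aH_c^+$. By (2), the space of kernels supported on $UaU$ is then one-dimensional. Since $U\cap aUa^{-1}=(aU_Na^{-1})U_MU_{\overline N}$, evaluation at $a$ identifies this space with
$$\mathrm{Hom}_{U_M}\bigl({}^a(\rho_{U_N}),\,\rho^{U_{\overline N}}\bigr).$$
So the image $W_a$ of $t_{\tilde a}$ is an irreducible representation of $U_M$.

By (6), $W_{ab}$ lies in both $W_a$ and $W_b$. Thus all the $W_a$ are equal to one space $W$. By (6) again, $t_{\tilde a}$ restricts to an automorphism of $W$. It satisfies $t_{\tilde a}\rho(m)=\rho(ama^{-1})t_{\tilde a}$ for $m\in U_M$.

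Now $U_M=\prod_i(U\cap M_i)$, so $W=W_0\otimes\dots\otimes W_r$. The class of $W$ is $\Lambda$-invariant. Hence conjugation by $\Pi_i$ is implemented by an operator acting on $W_i$ alone. These $r$ operators commute. By Schur's lemma, each $t_{\tilde a}|_W$ is a scalar multiple of a monomial in them. So the $t_{\tilde a}|_W$ commute. By (6), the scalar $\tilde a\tilde b\tilde a^{-1}\tilde b^{-1}$ equals $1$. ∎

We fix a section as in Theorem 4.1. Then $(P_\sigma)$ is $H$-equivariant, and $H_\sigma^+$ acts trivially on $P_\sigma$. Together, $\hat\rho_c$ and $\rho_c$ define a representation of $\mathrm{Stab}_H(c)U_c$, still denoted $\hat\rho_c$.

## 5. The bimodule and its Hecke algebra

The next lemma is known in depth-zero theory; see [SS], [MS], [Wa] and [La]. We include a short proof.

**Lemma 5.1.** *Let $\Gamma$ be an $H$-equivariant coefficient system of $R_0$-modules on $\mathcal B'(H)$. Suppose that for every face $\sigma'$ of every facet $\sigma$, including $\sigma'=\sigma$, the transition map identifies $\Gamma_\sigma$ with $\Gamma_{\sigma'}^{H_\sigma^+}$. Then the oriented chain complex of $\Gamma$ has homology only in degree zero. For every facet $\omega$, the map $\Gamma_\omega\to\mathbf H_0(\Gamma)^{H_\omega^+}$ is an isomorphism.*

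*Proof.* Fix $x\in\omega$ and put $K=H_x^+$. The chain modules have depth zero, and so does their homology. It is therefore enough to show that the $K$-invariants of the complex have homology $\Gamma_\omega$, concentrated in degree zero.

In an apartment containing $x$ and $\sigma$, consider the walls bounding an open half-space that contains $\sigma$ but not $x$. Let $n(\sigma)$ be their number, which is independent of the apartment. These are exactly the walls with respect to which $\sigma_x$ and $x$ have different positions. So if $\sigma'$ is a face of $\sigma$, then $n(\sigma')\le n(\sigma)$, with equality if and only if $\sigma'_x=\sigma_x$.

Filter the complex by $n$. The associated graded complex is a direct sum of complexes indexed by the facets $\gamma$ with $\gamma_x=\gamma$. The summand for $\gamma$ involves the faces $\sigma$ of $\gamma$ with $\sigma_x=\gamma$. All these faces have the same stabilizer $K_\gamma$ in $K$. By (B3), $\Gamma_\sigma^{K_\gamma}=\Gamma_\gamma$. So the $K$-invariants of the graded complex are
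$$\bigoplus_{\gamma\bmod K}\Gamma_\gamma\otimes D^\gamma,$$
where $D^\gamma$ is the integral cellular complex spanned by these faces.

The point $x$ lies in the affine span of $\gamma$. Suppose first that $\gamma$ is a simplex. Then $\sigma_x=\gamma$ if and only if $\sigma$ contains every vertex at which the barycentric coordinate of $x$ is $\le0$. If $x\notin\gamma$, these vertices form a nonempty proper subset. Then $D^\gamma$ is a shifted augmented chain complex of a simplex, and is contractible.

For a polysimplex, $D^\gamma$ is the tensor product of the complexes for its factors. It is thus contractible unless $\gamma=\omega$. Finally, $D^\omega$ is the chain complex of $\overline\omega$. ∎

Put $\mathcal W=\mathbf H_0(P_\bullet)$, a smooth $R_0[G\times H]$-module. Let $e_c\in\mathcal H_{R_0}(H)$ be the averaging idempotent of $H_c^+$. By Lemmas 3.4 and 5.1, $e_c\mathcal W=P_c$. The action on $\mathcal W$ therefore gives maps, compatible with composition,
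$$\Phi:e_d\,\mathcal H_{R_0}(H)\,e_c\longrightarrow\mathrm{Hom}_G(P_c,P_d).$$

**Theorem 5.2.** *Each $\Phi$ is an isomorphism, and $\Phi(e_dhe_c)$ is supported on $U_dhU_c$.*

*Proof.* We begin with supports. The map $\Phi(he_c):P_c\to P_{hc}$ is supported on $hU_c$, so we may assume $h=1$. If $c$ and $d$ are comparable, Lemma 3.3(2) shows that $\Phi(e_de_c)$ is induced from a map of representations of the larger of $U_c$ and $U_d$. It is thus supported on that group.

In general, let $c=c_0,\dots,c_n=d$ be the cells along a segment. The second equality in (1) gives $e_de_c=e_{c_n}\cdots e_{c_0}$. The first then shows that $\Phi(e_de_c)$ is supported on $U_dU_c$.

The component of $T\in\mathrm{End}_G(P_c)$ supported on $U_c$ is a scalar, which we call $\ell(T)$. By the support statement, $\ell(\Phi(e_che_c))$ is $1$ if $h\in H_c^+$ and $0$ otherwise.

Fix $g\in G$, and let $h_1,\dots,h_n$ represent $H_d^+\backslash(H\cap U_dgU_c)/H_c^+$. Then
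$$\ell\bigl(\Phi(e_ch_i^{-1}e_d)\,\Phi(e_dh_je_c)\bigr)$$
is the proportion of $u\in H_d^+$ with $h_i^{-1}uh_j\in H_c^+$. This is zero for $i\ne j$, and is a power of $p$ for $i=j$.

So the $\Phi(e_dh_je_c)$ form a basis of a direct summand of the module of maps supported on $U_dgU_c$. By (2), that module is free of rank at most $n$. Hence they form a basis of the whole module. Summing over the double cosets $U_dgU_c$ finishes the proof. ∎

## 6. The projector, and the proof of Theorem B

Call a pair $(gc,{}^g\rho_c)$, with $g\in G$ and $c$ a cell, a *labelled cell*. Only finitely many labelled cells meet a given compact subset of $\mathcal B(G)$. Indeed, $H$ acts cocompactly on $\mathcal B$, the group $G$ acts properly on $\mathcal B(G)$, and each labelled cell has an open stabilizer.

For $x\in\mathcal B(G)$, let $\mathcal E_x$ be the set of isomorphism classes of labels of the labelled cells containing $x$. It is a finite, possibly empty, set of irreducible representations of $G_x^+$. Put
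$$\varepsilon_x=\sum_{\rho\in\mathcal E_x}e_\rho\in\mathcal H_{R_0}(G).$$
Then $g\varepsilon_xg^{-1}=\varepsilon_{gx}$.

We use integration of semialgebraically constructible functions against the Euler characteristic $\chi$, where an open $k$-cell has measure $(-1)^k$. Fubini's theorem holds for this integral [Vi]. For a closed ball $\Sigma$ in $\mathcal B(G)$, put
$$z_\Sigma=\int_\Sigma\varepsilon_x\,d\chi(x).$$
This is a finite integral combination of the $\varepsilon_x$. The following formula is modelled on those of [MS] and [BKV].

**Theorem 6.1.** *For every $V\in\mathrm{Rep}_R(G)$ and $v\in V$, the vector $z_\Sigma v$ is independent of $\Sigma$ once $\Sigma$ contains a sufficiently large compact set. The limit $z=\lim z_\Sigma$ is an idempotent in the centre of $\mathrm{Rep}_R(G)$. The direct factor it defines is $\mathrm{Rep}_R(G)_\eta$.*

*Proof.* **Step 1: $\varepsilon_{y'}\varepsilon_y=\varepsilon_{y'}$ for $y'$ near $y$.** By local finiteness, every labelled cell containing $y'$ has $y$ in its closure. After conjugation it is $(c,\rho_c)$, and $y$ lies in a cell $d\le c$. By Clifford theory, the constituents of $\rho_c|_{U_d}$ are $U_c$-conjugates of $\rho_d$. Since $U_c$ fixes $y$, they all belong to $\mathcal E_y$.

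**Step 2: $\varepsilon_y\varepsilon_x=\varepsilon_{y'}\varepsilon_x$ for $y'\in[x,y]$ near $y$.** We may work over $\mathbb C$. Let $\rho\in\mathcal E_x$ and $\rho'\in\mathcal E_y$ satisfy $e_{\rho'}e_\rho\neq0$. By Step 1, it suffices to show that $\varepsilon_{y'}e_{\rho'}e_\rho=e_{\rho'}e_\rho$.

After conjugation, $x$ lies in a cell $b$ and $\rho=\rho_b$. Write $y\in gd$ and $\rho'={}^g\rho_d$. The representations $\rho$ and $\rho'$ have a common constituent on $G_x^+\cap G_y^+$, so $g\in U_bHU_d$. Conjugating by an element of $U_b$ and replacing $d$ by an $H$-translate, we may assume $g=1$. Then $y'\in\mathcal B$ lies in a cell $c\ge d$, and $U_cU_b=U_dU_b$ by (B2).

By Theorem 5.2, the maps $P_b\to P_d$ supported on $U_dU_b$ are spanned by the $\Phi(e_dhe_b)$ with $h\in H\cap U_dU_b$. Write $h=uu'$ with $u\in U_d$ and $u'\in U_b$. The segment $[hx,y]=u[x,y]$ contains $uy'=y'$. By (B2), $e_dhe_b=e_che_b$. So all these maps land in $P_c\subset P_d$.

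It follows that no irreducible constituent $\xi\not\cong\rho_c$ of $B_{d,c}$ admits a nonzero map $P_b\to\mathrm{ind}_{U_c}^G\xi$ supported on $U_cU_b$. Hence $e_\xi e_{\rho_b}=0$ for such $\xi$. Now $e_{\rho_d}=\sum_\xi e_{\rho_d}e_\xi$, summed over all constituents of $B_{d,c}$, and each $e_\xi$ commutes with $e_{\rho_d}$. Therefore $e_{\rho_d}e_{\rho_b}=e_{\rho_c}e_{\rho_d}e_{\rho_b}$, as required.

**Step 3: $z_\Sigma\varepsilon_x=\varepsilon_x$ for $x\in\Sigma$.** Partition $\Sigma\setminus\{x\}$ according to the facet containing the points of $[x,y)$ close to $y$. There are finitely many parts. Each is semialgebraic and lies in an apartment containing $x$.

A ray from $x$ in that apartment meets the part in the empty set or in a half-open interval $(a,b]$. By Step 2, $y\mapsto\varepsilon_y\varepsilon_x$ is a left-continuous step function on this interval. Half-open intervals have $\chi=0$, so its integral there vanishes. By Fubini's theorem for the radial projection, its integral over each part vanishes. Only the point $x$ contributes.

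**Step 4: stabilization.** The space $I=\sum_x\varepsilon_x\mathcal H_{\mathbb C}(G)$ is a two-sided ideal containing every $z_\Sigma$. Let $K$ be an open pro-$p$ subgroup, with averaging idempotent $e_K$. By Bernstein's noetherianity theorem [Be], the right module $e_KI\subset e_K\mathcal H_{\mathbb C}(G)$ is finitely generated.

By Step 3, there is a finite set $\Omega\subset\mathcal B(G)$ such that left multiplication by $z_\Sigma$ is the identity on $e_KI$ whenever $\Sigma\supset\Omega$. For $\Sigma,\Sigma'\supset\Omega$ this gives
$$z_\Sigma e_Kz_{\Sigma'}=e_Kz_{\Sigma'}.$$
All three factors are self-adjoint for $f^*(g)=\overline{f(g^{-1})}$. Exchanging $\Sigma$ with $\Sigma'$ and taking adjoints gives $z_\Sigma e_Kz_{\Sigma'}=z_\Sigma e_K$. So $z_\Sigma e_K$ is independent of $\Sigma\supset\Omega$. This identity holds in $\mathcal H_{R_0}(G)$, and hence over $R$.

Thus $z$ is a well-defined natural endomorphism of every smooth $V$. It commutes with $G$, because $gz_\Sigma g^{-1}=z_{g\Sigma}$. Its image lies in $\sum_x\varepsilon_xV$, and it is the identity on this submodule by Step 3. That submodule is the sum of the images of all maps $P_c\to V$, which is the subrepresentation generated by the $e_{\eta_x}V$. ∎

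**Proof of Theorem B.** By Theorem 6.1, $\mathrm{Rep}_R(G)_\eta$ is a direct factor. It has the finitely generated projective generators $P_c\otimes R$. Likewise, $\mathrm{Rep}_R(H)_0$ has the finitely generated projective generators $Q_c=\mathcal H_R(H)e_c$.

The functor $\mathcal F$ preserves colimits, and $\mathcal F(Q_c)=e_c\mathcal W\otimes R=P_c\otimes R$. On morphisms between the $Q_c$, it is $\Phi\otimes R$ composed with the anti-involution $h\mapsto h^{-1}$. This is bijective by Theorem 5.2. By Morita theory, $\mathcal F$ is an equivalence. ∎

We record the effect of $\mathcal F$ on induced representations. Let $H_c^+\subset K\subset\mathrm{Stab}_H(c)$, and let $\tau$ be a representation of $K/H_c^+$. Writing $P_c=R_0[G]\otimes_{U_c}\rho_c$, an element $k\in K$ acts by $g\otimes w\mapsto gk^{-1}\otimes\hat\rho_c(k)w$. Therefore
$$\mathcal F(\mathrm{ind}_K^H\tau)=(\mathcal W\otimes\tau)_K=(P_c\otimes\tau)_K=\mathrm{ind}_{KU_c}^G(\hat\rho_c\otimes\tau).\tag{7}$$

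## 7. Proof of Theorem A

Let $G$ be as in the introduction. Let $\theta$ be a semisimple character attached to $\beta$, with endo-parameter $\mathfrak t$, and let $H=G_\beta$.

**The hypotheses (H1)–(H3).** The algebra generated by $\beta$ is a product of fields $E_i$, and the natural module of $G$ decomposes accordingly. In the linear case, each index $i$ contributes a factor $\mathrm{GL}_{m_i}(D_i)$ to $H$, with $D_i$ a division algebra.

In the classical case, the adjoint involution permutes the indices. Each exchanged pair contributes a linear factor of the same kind. Each fixed index contributes a connected classical group. The latter has compact centre unless it is the split $\mathrm{SO}_2\cong\mathrm{GL}_1$, which we count as linear.

Let $H_1,\dots,H_r$ be the linear factors and $H_0$ the product of the others. Let $A_i\subset H_i$ be the scalars from $F^\times$. The centralizer $M$ of $\prod A_i$ has the product form required in (H3). It is the group $M_c$ of [HKSS2, §3.2].

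The embedding $\mathcal B(H)\subset\mathcal B(M)\subset\mathcal B(G)$ is constructed in [BL], [BSt] and [Sk1]. It regards a lattice function over the $\mathfrak o_{E_i}$ as a lattice function over $\mathfrak o_F$. It maps apartments into apartments by rational affine maps. In both groups, the pro-$p$ radical at a point consists of the elements congruent to $1$ modulo the radical of the associated hereditary order. This gives (H1), and shows that every cell contains a rational point.

The index $[H_x:H_{x,0}]$ is $1$ in the linear case and a power of $2$ in the classical case. This gives (H2).

**The Heisenberg system.** Let $\mathcal X$ be the set of rational points of $\mathcal B(H)$, that is, the points given by lattice sequences. For $x\in\mathcal X$, let $\theta_x$ be the transfer of $\theta$ to $x$. Let $\eta_x$ be the unique irreducible representation of $J_x=J_x^1$ containing $\theta_x$. By construction, $H_x^+\subset J_x\subset G_x^+$, and $H_x$ normalizes $J_x$ and $\eta_x$. We use two known results.

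* **(I1)** *The representations $\eta_x$ satisfy $(*)$.* This is [KS, Theorem 4.1], which generalizes [BK, 5.1.8]. For the linear groups and the inner forms, see [HKSS1, §4] and [Sk2].
* **(I2)** *One has $\mathrm{Rep}_R(G)=\prod_{\mathfrak t}\mathrm{Rep}_R(\mathfrak t)$, and each $\mathrm{Rep}_{R_0}(\mathfrak t)$ is indecomposable.* This is [HKSS1, Theorem 1.1]. Here $\mathrm{Rep}_R(\mathfrak t)$ consists of the representations all of whose irreducible subquotients have endo-parameter $\mathfrak t$.

By (I1), Theorem B applies. Every irreducible quotient of $\mathrm{ind}_{J_x}^G\eta_x\otimes R$ contains $\theta_x$. So (I2) gives $\mathrm{Rep}_R(G)_\eta\subset\mathrm{Rep}_R(\mathfrak t)$.

For $R=R_0$, the left side is a nonzero direct factor and the right side is indecomposable, so they are equal. Choose one system $\eta$ for each $\mathfrak t$. The categories $\mathrm{Rep}_{R_0}(G)_\eta$ then decompose $\mathrm{Rep}_{R_0}(G)$, and the same holds over any $R$ by restriction of scalars. The inclusions are therefore equalities for every $R$. This gives the equivalence, and the formula for $\mathcal F$ shows that it commutes with extension of scalars.

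Finally, let $x\in\mathcal X\cap c$, and identify $\rho_c$ with the representation induced from a monomial model of $\eta_x$. Since $\rho_c$ is irreducible over $\mathbb C$, it contains $\eta_x$ exactly once. This copy is stable under $\hat\rho_c(H_x)$, and so carries an extension $\kappa_x$ of $\eta_x$ to $H_xJ_x$. For $H_x^+\subset K\subset H_x$ we have $\hat\rho_c|_{KU_c}=\mathrm{Ind}_{KJ_x}^{KU_c}\kappa_x$. The last assertion of Theorem A now follows from (7). ∎

## 8. Resolutions and the Broussous–Schneider complex

We recall the complex of [BS, §V]. Let $G=\mathrm{GL}_n(F)$, and suppose that $E=F[\beta]$ is a field. The cells are then the facets of $\mathcal B(H)$, and $\rho_\sigma$ is the representation $\eta(\mathfrak A)$ of [BS]. The $G$-translates of the simplices of $\mathcal B'(H)$ in $\mathcal B'(G)$ form a simplicial complex $X[E]$.

Write $V^{\rho_\sigma}=e_{\rho_\sigma}V$. A representation $V$ defines a $G$-equivariant coefficient system on $X[E]$, with inclusions as transition maps. Its value at a simplex $\sigma$ of $\mathcal B'(H)$ is
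$$V[\sigma]=\sum_{g\in\mathrm{Stab}_G(\sigma)}gV^{\rho_\sigma}.$$

**Theorem C.** *In the situation of Theorem A, let $V=\mathcal F(\pi)$ be any object of $\mathrm{Rep}_R(\mathfrak t)$.*

1. *If $H$ has compact centre, then $V$ has a resolution of length at most $\dim\mathcal B(H)$ whose term of degree $q$ is*
$$\bigoplus_\sigma\mathrm{ind}_{H_xJ_x^1}^G\bigl(\kappa_x\otimes\pi^{H_x^+}\otimes\mathrm{or}_\sigma\bigr).$$
*Here $\sigma$ runs over the $H$-orbits of $q$-dimensional facets, $x$ is the barycentre of $\sigma$, and $\mathrm{or}_\sigma$ is its orientation character.*
2. *If $G=\mathrm{GL}_n(F)$ and $F[\beta]$ is a field, then the augmented complex $C_\bullet^{\mathrm{or}}(X[E],V[\cdot])\to V\to0$ is exact.*

*Proof.* Apply Lemma 5.1 to the system $\sigma\mapsto\pi^{H_\sigma^+}$. The map $\mathbf H_0\to\pi$ is a map of depth-zero representations which is bijective on all $H_\sigma^+$-invariants, so it is an isomorphism. The chain complex thus resolves $\pi$.

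Applying the exact functor $\mathcal F$ gives a resolution of $V$ with terms
$$\Bigl(\bigoplus_{\dim\sigma=q}P_\sigma\otimes\pi^{H_\sigma^+}\otimes\mathrm{or}_\sigma\Bigr)_H.\tag{8}$$
Its differentials are induced by the inclusions of both factors. Part (1) follows from the formula in Theorem A.

For part (2), identify $\rho_\sigma$ with the functions in $P_\sigma$ supported on $U_\sigma$. We have
$$\pi^{H_\sigma^+}=\mathrm{Hom}_H(Q_\sigma,\pi)=\mathrm{Hom}_{U_\sigma}(\rho_\sigma,V).$$
So the natural map $w\otimes v\mapsto[w\otimes v]$ identifies $\rho_\sigma\otimes\pi^{H_\sigma^+}$ with $V^{\rho_\sigma}$.

Send $gw\otimes v\otimes\sigma$ to the chain with value $g[w\otimes v]$ on the oriented simplex $g\sigma$. This is well defined on (8), because $U_\sigma$ fixes $\overline\sigma$ pointwise and the assignment is $H$-invariant.

It is also a map of complexes. For a face $\sigma'$ of $\sigma$, the image of $w$ in $P_{\sigma'}$ has the form $\sum u_iw_i$ with $u_i\in U_\sigma$ and $w_i\in\rho_{\sigma'}$, and each $u_i$ fixes $\sigma'$. The map clearly respects the augmentations.

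It remains to prove bijectivity. By [BS, (I.3.4)], the $H$-orbits of simplices of $\mathcal B'(H)$ correspond bijectively to the $G$-orbits of simplices of $X[E]$. Let $N_H$ and $N_G$ be the stabilizers of $\sigma$ in $H$ and $G$. By (7), on the orbit of $\sigma$ our map is
$$\mathrm{ind}_{N_HU_\sigma}^G(V^{\rho_\sigma}\otimes\mathrm{or}_\sigma)\longrightarrow\mathrm{ind}_{N_G}^G(V[\sigma]\otimes\mathrm{or}_\sigma).$$
The stabilizer of the class of $\rho_\sigma$ in $N_G$ is $N_G\cap U_\sigma HU_\sigma=N_HU_\sigma$. So $V[\sigma]$ is the direct sum of the distinct isotypic components $gV^{\rho_\sigma}$, for $g\in N_G/N_HU_\sigma$. The map is therefore an isomorphism. ∎

For $R=\mathbb C$ and $V$ in the Bernstein block of a simple type, the coefficient system is supported on the subcomplex $X[L]$ of [BS, (VIII.2.6)]. Part (2) then says that the complex [BS, (IX.1)] is exact. Its terms are induced from open subgroups that are compact modulo the centre. So if $V$ has a central character, it is a projective resolution among representations with that central character, as conjectured in [BS].
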